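# Large deviations of all polynomial orders for the infinite-horizon Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sample-path large deviations of the planar periodic Lorentz gas with infinite horizon, in continuous time and for every continuous observable. A deviation that needs $j$ free flights of macroscopic length has probability asymptotic to an explicit multiple of $t^{-j}$. For $j\ge2$ the limit is not that of a renewal process, since it contains contact terms that depend on the curvature of the scatterers. These terms disappear for the position of the particle, whose tail we compute in the directions that contain no corridor.

## 1. Introduction

This article is about rare fluctuations of a particle that moves at unit speed and reflects elastically from a $\mathbb Z^2$-periodic array of convex scatterers. Let $Q\subset\mathbb T^2$ be the table, $\Phi^s$ the billiard flow on $Q\times S^1$, and $\mathbf P$ the normalized Liouville measure. For a continuous $f:Q\times S^1\to\mathbb R^q$ of mean zero, put
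$$Y_t(s)=\frac1t\int_0^{ts}f\circ\Phi^x\,dx,\qquad 0\le s\le1. \tag{1.1}$$
We seek the asymptotics of $\mathbf P(Y_t\in A)$ for sets of paths $A$ bounded away from zero. When $f$ is the velocity, $Y_t(1)=X_t/t$, where $X_t$ is the displacement in the plane.

We assume that the horizon is infinite, so that there are *corridors*, or strips free of scatterers. Typical fluctuations of $X_t$ are then Gaussian on the scale $\sqrt{t\log t}$. This was predicted by Bleher (1992), and proved by Szász and Varjú (2007) in discrete time and by Chernov and Dolgopyat (2009) for the flow.

Less is known about large deviations. Exponential estimates hold for Hölder observables of the collision map (Melbourne and Nicol, 2008; Rey-Bellet and Young, 2008). They fail for the flow, because the probability of no collision before time $t$ is of order $1/t$ (Bleher, 1992; Nándori, Szász and Varjú, 2014). The correlation bound of Bálint, Butterley and Melbourne (2019) gives an upper bound $O(t^{-1}\log t)$ for deviations of smooth time averages. In discrete time, Melbourne, Pène and Terhesiu (2021) proved local upper bounds for the displacement, which do not distinguish between directions.

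Fouxon and Ditlevsen (2019) name the tail of $X_t$ as one of the main open problems for this model. They derive its leading term for a Lévy walk, the model with independent flights used by Zarfaty et al. (2018). That term is carried by the corridor directions and vanishes on every set that avoids them.

As an illustration, place discs of radius $\rho\in(\sqrt2/4,1/2)$ at the points of $\mathbb Z^2$, so that all corridors are horizontal or vertical. Put $c=(1-2\rho)^2/(\pi(1-\pi\rho^2))$. If $B\subset\mathbb R^2$ is bounded away from the axes and $\partial B$ is Lebesgue null, we prove that
$$t^2\,\mathbf P(X_t/t\in B)\to c^2\int_{B\cap\{|x_1|+|x_2|<1\}}\frac{2(1-|x_1|-|x_2|)+|x_1x_2|}{2|x_1x_2|^3}\,dx. \tag{1.2}$$
For a general table and observable, our result has the form
$$t^{j}\,\mathbf P(Y_t\in A)\to\mathbf C_j(A), \tag{1.3}$$
where $j$ is the least number of macroscopic flights that can produce a path in $A$, and $\mathbf C_j$ is explicit.

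The case $j=1$ is the familiar single big jump. The difficulty lies in $j\ge2$, because long flights are strongly dependent. A flight of length of order $t$ is followed by another within two collisions with probability of order $1/t$. This is also the order of the probability of an unrelated long flight anywhere in $[0,t]$. We must therefore identify every mechanism of this order and exclude all others, including a rapid transfer between corridors.

*Related work.* For independent increments, results of the form (1.3) are due to Lindskog, Resnick and Roy (2014) and Rhee, Blanchet and Zwart (2019), whose formulation we adopt. Extensions cover affine recursions (Chen, Rhee and Zwart, 2020) and Poisson cluster processes (Baeriswyl and Wintenberger, 2025). For heavy-tailed observables of chaotic maps, Freitas, Freitas, Muhammad and Todd (2026) treat deviations caused by one cluster of large values. Joint estimates for pairs of long flights go back to Szász and Varjú (2007) and Chernov and Dolgopyat (2009); see also the moment bounds of Bálint and Terhesiu (2024). Here we need sharp exponents for any number of flights.

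Section 2 collects the facts that we quote. Section 3 estimates the joint law of long flights and proves (1.3). Section 4 treats the displacement and other examples, and Section 5 lists some remaining questions.

### 1.1. Notation

The scatterers are the $\mathbb Z^2$-translates of finitely many compact convex sets. They are pairwise disjoint and have $C^3$ boundaries of positive curvature. Flight $l$ runs from collision $l$ to collision $l+1$. Constants $C$ may change from line to line.

| Symbol | Meaning |
|---|---|
| $M,\ F$ | collision space modulo $\mathbb Z^2$, with coordinates $(r,\varphi)$, and collision map |
| $\mu$ | the invariant probability $\cos\varphi\,dr\,d\varphi/(2\lvert\partial Q\rvert)$ |
| $\tau,\ \bar\tau$ | flight time, which is bounded below, and its mean $\pi\lvert Q\rvert/\lvert\partial Q\rvert$ |
| $\kappa_l\in\mathbb Z^2$ | change of cell in flight $l$, equal to the flight vector up to $O(1)$ |
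| $\xi_l$ | $\kappa_l$ together with the classes modulo $\mathbb Z^2$ of the two scatterers joined |
| $\gamma_l$ | $\cos\varphi$ at collision $l$ |
| $O(t^{-\infty})$ | $O(t^{-m})$ for every $m$ |

## 2. Corridors, hyperbolicity and convergence of measures

A corridor is a maximal open strip that meets no scatterer. It has rational direction, a width $d$, and a period $\ell$, the length of the primitive lattice vector along it. Scatterers touch each of its edges in an $\ell$-periodic set of *tangency points*. The *depth* of a point is its distance from the corridor under discussion.

Let $\mathcal W$ be the family of all subarcs of unstable manifolds of $F$. The homogeneity strips are cut out of $M$ by the lines $|\varphi|=\pi/2-k^{-2}$, $k\ge k_0$. We use the following known properties, which hold for infinite horizon.

**(B1)** There are finitely many corridors modulo $\mathbb Z^2$. Every sufficiently long flight crosses a corridor from one edge to the other, and lies in it apart from two end pieces of bounded length (Bleher, 1992; Szász and Varjú, 2007).

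**(B2)** Arcs in $\mathcal W$ are increasing curves of bounded length. Each meets a set $\{\kappa_0=m\}$ in a bounded number of arcs on which $F$ is smooth. Their images belong to $\mathcal W$, and $F$ expands them by a factor at least $\tau/(C\gamma_1)$ (Chernov and Markarian, 2006, Chapter 4).

**(B3)** *Growth lemma.* If $W\in\mathcal W$ lies in one homogeneity strip, then $F^nW$ splits, up to countably many points, into arcs $W_i\in\mathcal W$ with $\sum_i\sup_{W_i}J_n\le C$. Here $J_n$ is the Jacobian of $F^{-n}$ along $W_i$, and $C$ does not depend on $W$ or $n$ (Chernov and Markarian, 2006, Chapter 5; for this form, with time reversed, see Demers and Zhang, 2011).

**(B4)** *Coupling.* The conditional measures of $\mu$ on the homogeneous unstable manifolds $W(x)$ have densities comparable to $1/|W(x)|$, and $\int|W(x)|^{-1}d\mu<\infty$. If $A$ is a union of these manifolds, then $\mu(\cdot\mid A)$ and $\mu$ can be coupled so that, for $n\ge C(1+|\log\mu(A)|)$, the $n$-th images lie on a common stable manifold with probability at least $1-Ce^{-n/C}$. This is the coupling lemma for standard families, applied once the family has become proper (Chernov and Markarian, 2006, Chapter 7; Chernov and Dolgopyat, 2009).

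**(B5)** For Lipschitz $h:M\to\mathbb R$ and $\varepsilon>0$,
$$\mu\Big(\Big|\sum_{l<n}h\circ F^l-n\mu(h)\Big|>\varepsilon n\Big)=O(n^{-\infty})$$
(Melbourne and Nicol, 2008; Demers and Zhang, 2011).

**Lemma 2.1.** *If $A\in\sigma(\xi_l:l<0)$ and $B\in\sigma(\xi_l:l\ge n)$, then $|\mu(A\cap B)-\mu(A)\mu(B)|\le Ce^{-n/C}$.*

*Proof.* The set $A$ is a union of unstable manifolds, and $F^nB$ is a union of stable manifolds. If $n\ge C(1+|\log\mu(A)|)$, apply (B4). Otherwise $\mu(A)$ is itself exponentially small. ∎

We also use Theorem 2 of Merlevède, Peligrad and Rio (2009). For a stationary centered sequence $U_l$ that is bounded by $L$ and exponentially strongly mixing, and for $n\ge2$, it gives
$$\Pr\Big(\Big|\sum_{l<n}U_l\Big|\ge x\Big)\le2\exp\Big(-\frac{x^2}{C(n\sigma^2+L^2+xL\log^2n)}\Big),\qquad \sigma^2=\sum_{l\in\mathbb Z}|\mathrm{Cov}(U_0,U_l)|. \tag{2.1}$$
The constant $C$ depends only on the mixing rate.

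The next lemma iterates the well-known square-root relation between successive long flights (Szász and Varjú, 2007).

**Lemma 2.2.** *Fix $K$. Suppose that $|\kappa_0|>z$ with $z$ large, and that flight 0 crosses a corridor in the direction $v$. For $|l|\le K$, the depth of flight $l$ and its angle with $v$ are at most $Cz^{-2^{-|l|}}$. Moreover,*
$$\gamma_i,\ \gamma_{1-i}\le Cz^{-2^{-i}},\qquad1\le i\le K.$$

*Proof.* The case $l=0$ follows from (B1). Suppose a flight has depth and angle at most a small $\delta$. It ends on a scatterer that touches the corridor. By positive curvature, it ends within $C\sqrt\delta$ of the tangency point. So $\cos\varphi\le C\sqrt\delta$ there, and the next flight has angle at most $C\sqrt\delta$.

If that flight reached depth $C'\sqrt\delta$ with $C'$ large, it would advance by more than $\ell$ at small positive depth. It would then pass beneath a tangency point, and hence through a scatterer. Induction and time reversal complete the proof. ∎

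Let $\mathcal C=C([0,1],\mathbb R^q)$ carry the uniform norm, and let $D\subset\mathcal C$ be closed. Measures converge *in $\mathbb M(\mathcal C\setminus D)$* if the integrals converge for every bounded, uniformly continuous function that vanishes within some positive distance of $D$. Equivalently, the usual portmanteau inequalities hold for sets bounded away from $D$ (Lindskog, Resnick and Roy, 2014, Theorem 2.1).

## 3. The joint law of long flights

### 3.1. Grazing collisions

For a Borel set $E\subset M$, define
$$\|E\|=\sup_{W\in\mathcal W}\operatorname{length}(W\cap E).$$
This is a relative of the weak norm of Demers and Zhang (2011), except that our arcs may cross many homogeneity strips. Cutting them at every step would lose the exponents that we need. By (B4), $\mu(E)\le C\|E\|$.

**Lemma 3.1.** *For all $E$, $0<h\le1$ and $n\ge0$:*

(a) $\|\{\gamma_1\le h\}\cap F^{-1}E\|\le Ch\log(2/h)\,\|E\|$;

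(b) $\|F^{-n}E\|\le C\|E\|$.

*Proof.* (a) By (B1), the values $m$ of $\kappa_0$ lie within bounded distance of finitely many lines. By Lemma 2.2, $\gamma_1\le C(1+|m|)^{-1/2}$ on $\{\kappa_0=m\}$. Hence (B2) bounds the left side by
$$C\|E\|\sum_{k\ge1}\frac{\min(h,k^{-1/2})}{k}\le Ch\log(2/h)\,\|E\|.$$

(b) Fix $h$ so small that the factor in (a) is at most $1/2$. The set $\{\gamma_0>h\}$ meets finitely many strips. So (B3) gives $\|\{\gamma_0>h\}\cap F^{-n}E\|\le C\|E\|$ for all $n$.

Now split $F^{-n}E$ according to whether $\gamma_1>h$. Apply (a) at level 1 to the first part and at level $h$ to the second. This gives
$$\|F^{-n}E\|\le C\|E\|+\tfrac12\|F^{-(n-1)}E\|,$$
and (b) follows by iteration. ∎

Apply (a) and (b) alternately, starting from the latest index. For any distinct integers $l_1,\dots,l_k$ and any $h_i\in(0,1]$, we obtain
$$\mu(\gamma_{l_1}\le h_1,\dots,\gamma_{l_k}\le h_k)\le C^k\prod_{i=1}^kh_i\log(2/h_i). \tag{3.1}$$

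Put $\omega(1)=1$ and $\omega(k)=\sum_{i=1}^k2^{-\min(i,\,k+1-i)}$ for $k\ge2$. Thus $\omega(2)=1$, $\omega(3)=5/4$ and $\omega(k)\uparrow2$.

**Proposition 3.2.** *For $j\ge1$ and $\varepsilon>0$ there is $C$ such that, for all $L\ge1$ and $n_1<\dots<n_j$,*
$$\mu\big(|\kappa_{n_1}|>L,\dots,|\kappa_{n_j}|>L\big)\le CL^{\varepsilon-2}\prod_{i<j}L^{-\omega(n_{i+1}-n_i)}.$$

*Proof.* We may assume that $L$ is large. Fix $K$, and apply (3.1) to all collisions within $K$ steps of one of the $j$ flights. Give each collision the level that Lemma 2.2 provides from the nearest such flight.

Up to logarithms, the collisions before the first flight contribute $L^{-1+2^{-K}}$, and so do those after the last flight. If $n_{i+1}-n_i=k\ge2$, the collisions in between contribute at most $L^{-\omega(k)+2^{1-K}}$. If $k=1$, both flights make an angle $O(1/L)$ with the same direction, so their common collision can be given the level $C/L$. Now take $K$ large. ∎

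### 3.2. Successive crossings of a corridor

Fix a corridor and a direction $v$ along it. For a tangency point $p$, let $\rho_p$ be the radius of curvature at $p$. Let $a_p$ and $b_p$ be the distances to the preceding and following tangency points on the same edge.

A *chain* is a sequence $\mathbf p=(p_0,\dots,p_k)$ of tangency points, alternately on the two edges, with $m_l=(p_l-p_{l-1})\cdot v>0$. Chains are taken modulo $\mathbb Z^2$. Let $[\mathbf p]\subset M$ be the event that collisions $0,\dots,k$ occur on the corresponding scatterers. For $0<l<k$, put
$$\beta_l=\frac{d\rho_{p_l}}8\max\Big\{\frac{m_l}{a_{p_l}m_{l+1}^2},\ \frac{m_{l+1}}{b_{p_l}m_l^2}\Big\}.$$

**Lemma 3.3.** *Fix $k\ge1$ and $\delta>0$. Uniformly as $\min_lm_l\to\infty$,*
$$\mu[\mathbf p]\le(1+o(1))\,\frac{b_{p_0}a_{p_k}d^2}{2|\partial Q|}\prod_{l=1}^km_l^{-3}\prod_{l=1}^{k-1}\frac{d\rho_{p_l}(m_l+m_{l+1})}4. \tag{3.2}$$
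*Asymptotic equality holds if all $\beta_l\le1-\delta$. If some $\beta_l\ge1+\delta$, then $[\mathbf p]$ is eventually empty.*

*Proof.* We parametrize a trajectory by the point $x^-$ where its first flight enters the corridor and the point $x^+$ where its last flight leaves it. By (B1), these lie within bounded distance of $p_0$ and $p_k$.

*The reflecting polygon.* Given $x^\pm$, minimize the length of the polygon $x^-,q_1,\dots,q_{k-1},x^+$, where $q_l$ ranges over the scatterer at $p_l$. This is a convex problem. Let $u_l$ be the unit direction of the $l$-th side, and $\theta_l>0$ its angle with $v$.

The transverse components of the $u_l$ alternate in sign, so $u_{l+1}\ne u_l$. A polygon is therefore a minimizer exactly when each $q_l$ is a boundary point at which $u_{l+1}-u_l$ is a positive multiple of the outer normal. This is the law of reflection. The minimizer is unique, because the midpoint of two distinct minimizers would have a vertex in the interior of a scatterer.

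The tangent at $q_l$ is parallel to $u_l+u_{l+1}$, and the normal there points towards the corridor. Hence
$$q_l=p_l+o(1),\qquad\theta_l\sim\frac d{m_l},\qquad\operatorname{depth}(q_l)=(1+o(1))\,\frac{\rho_{p_l}(\theta_{l+1}-\theta_l)^2}8.$$

*Obstructions.* At depth $o(1)$, the scatterers occupy only $o(1)$-neighbourhoods of the tangency points. So the side arriving at $q_l$ is unobstructed at that end if the ratio $\operatorname{depth}(q_l)/(a_{p_l}\theta_l)$ is below 1 by a fixed margin. If the ratio is above 1 by a fixed margin, the side passes through the preceding scatterer. The ratio equals
$$(1+o(1))\frac{d\rho_{p_l}m_l}{8a_{p_l}m_{l+1}^2}+o(1).$$
The outgoing side is treated in the same way. Together they give the conditions on $\beta_l$.

Prolonged beyond $x^+$, the last side first meets the scatterer at $p_k$ exactly when $x^+$ lies between $p_k$ and the preceding tangency point, up to $o(1)$. Thus $x^+$ ranges over a length $a_{p_k}+o(1)$. Similarly, $x^-$ ranges over a length $b_{p_0}+o(1)$.

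*The density.* On the first flight, $d\mu=\sin\theta_1\,dx^-d\theta_1/(2|\partial Q|)$. For fixed $x^-$ we have $\sin\theta_k\,|dx^+|=J\,|d\theta_1|$. Here $J$ is the upper right entry of the product of the flight and collision matrices
$$\begin{pmatrix}1&\tau_l\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\2/(\rho(q_l)\gamma_l)&1\end{pmatrix},$$
where $\tau_l\sim m_l$ are the side lengths and $\gamma_l=\sin\frac{\theta_l+\theta_{l+1}}2$. The nonzero off-diagonal entries all tend to infinity, so
$$J\sim\prod_{l=1}^km_l\prod_{l=1}^{k-1}\frac4{\rho_{p_l}(\theta_l+\theta_{l+1})}.$$
Integrating $\theta_1\theta_k/(2|\partial Q|J)$ over $x^\pm$ gives (3.2) and the case of equality. ∎

The *type* $e$ of a sufficiently long flight consists of its corridor modulo $\mathbb Z^2$, its direction $v_e$ along the corridor, and its edge of arrival. Let $\bar e$ be the type with the two edges exchanged. Let $\mathcal P_e$ be the set of tangency points on the arrival edge, modulo $\ell$. Define
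$$c_e=\frac{\ell d^2}{2\pi|Q|}.$$
We have $\sum_{\mathcal P_e}a_p=\sum_{\mathcal P_e}b_p=\ell$. The case $k=1$ of Lemma 3.3 therefore recovers the known tail
$$\mu(\tau>z,\ \text{type }e)\sim\frac{\bar\tau c_e}{2z^2}. \tag{3.3}$$

### 3.3. Main result

A *configuration of $j$ flights* consists of types $e_1,\dots,e_j$, durations $r_1,\dots,r_j>0$, pauses $g_1,\dots,g_{j-1}\ge0$, and the time $w\in\mathbb R$ at which the first flight ends. Flight $i$ occupies the interval $I_i=[u_i,u_i+r_i]$, where $u_1=w-r_1$ and $u_{i+1}=u_i+r_i+g_i$. Let $\mathbb E_j$ be the space of configurations. For $j\ge2$ we also allow $r_1=\infty$ and $r_j=\infty$.

Define the *contact kernel*
$$H(e,r;e',r')=\begin{cases}\dfrac d{4\ell}\,(r+r')\displaystyle\sum_{p\in\mathcal P_e}\rho_p,&e'=\bar e,\\[3mm]\dfrac d{4\ell^2}\displaystyle\sum_{p\in\mathcal P_e}\sum_{p'\in\mathcal P_{\bar e}}\min\{b_{p'}\rho_p\,r,\ a_p\rho_{p'}\,r'\},&e'=e,\\[3mm]0,&\text{otherwise,}\end{cases}$$
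and the following measure on $\mathbb E_j$:
$$\nu_j=c_{e_1}\,dw\,\prod_{i=1}^j\frac{dr_i}{r_i^3}\ \prod_{i=1}^{j-1}\Big[c_{e_{i+1}}\,dg_i+H(e_i,r_i;e_{i+1},r_{i+1})\,\delta_0(dg_i)\Big]. \tag{3.4}$$

From now on, fix $j$ and put $\eta=1/(100(j+1))$ and $L=t^{1-\eta}$. We call flight $l$ *long* if $|\kappa_l|>L$, and *short* otherwise. The short flights behave typically with overwhelming probability.

**Lemma 3.4.** *Let $h$ be continuous on $Q\times S^1$, and let $\hat h(x)=\int_0^{\tau(x)}h(\Phi^sx)\,ds$. For all $T,\varepsilon>0$,*
$$\mu\Big(\max_{n\le Tt}\Big|\sum_{l<n}\hat h\circ F^l\,\mathbf 1_{\{|\kappa_l|\le L\}}-n\mu(\hat h)\Big|>\varepsilon t\Big)=O(t^{-\infty}).$$

*Proof.* Fix a large $L_0$. The function $\hat h\mathbf 1_{\{|\kappa_0|\le L_0\}}$ is bounded and almost everywhere continuous. By (3.3), its mean is $\mu(\hat h)+O(1/L_0)$. It lies between two Lipschitz functions with arbitrarily close means, so (B5) controls its sums. Values of $n$ below a small multiple of $t$ are covered by boundedness.

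The remaining terms are at most $CU_l$ in absolute value, where $U_l=|\kappa_l|\mathbf 1_{\{L_0<|\kappa_l|\le L\}}$. By (3.3), $U_l$ has mean $O(1/L_0)$ and variance $O(\log L)$. By Lemma 2.1,
$$\sigma^2\le C\sum_l\min(\log L,\ L^2e^{-|l|/C})\le C\log^2L.$$
Thus (2.1) bounds the probability of a deviation of order $t$ by $2\exp(-t^\eta/(C\log^2t))$. Sum over $n$, and choose $L_0$ large in terms of $T/\varepsilon$. ∎

For a trajectory with law $\mathbf P$, each $j$-tuple of long flights gives a point of $\mathbb E_j$ once time is divided by $t$. Let $\nu_{j,t}(B)$ be $t^j$ times the expected number of these points in $B$. Let $N_t$ be the number of long flights that meet $[0,t]$.

**Proposition 3.5.** *As $t\to\infty$, $\nu_{j,t}\to\nu_j$ vaguely on $\mathbb E_j$, and $\mathbf E\binom{N_t}{j+1}=o(t^{-j})$.*

*Proof.* The flow is the suspension of $(F,\mu)$ with roof $\tau$. Hence the pairs (collision time, collision state) have mean measure $\bar\tau^{-1}ds\,d\mu$. It follows that $\nu_{j,t}=dw\otimes\nu'_{j,t}$, where
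$$\nu'_{j,t}(B)=\frac{t^{j+1}}{\bar\tau}\sum_{0=n_1<\dots<n_j}\mu\big(\text{flights }n_1,\dots,n_j\text{ are long and }(g,r,e)\in B\big). \tag{3.5}$$
It suffices to treat boxes $B$ with fixed types, $0\le g_i\le G_i$ and $r_i^-<r_i\le r_i^+$. Here $G_i>0$, $r_i^->0$, and $r_i^+=\infty$ is allowed only for $i\in\{1,j\}$. On such a box the gaps $k_i=n_{i+1}-n_i$ are at most $Tt$, for some constant $T$.

*Step 1: negligible tuples.* We have $L^{\eta-2}\le t^{-2+3\eta}$, and $\omega(k)\ge2-\eta$ for all large $k$. Therefore
$$\sum_{k\le Tt}L^{-\omega(k)}\le Ct^{-1+3\eta},\qquad\sum_{3\le k\le\sqrt t}L^{-\omega(k)}\le Ct^{-5/4+3\eta}.$$
By Proposition 3.2, the expected number under $\mu$ of $m$-tuples of long flights that start at index 0 and have gaps at most $Tt$ is
$$O(t^{-m-1+3m\eta}). \tag{3.6}$$
For $m=j+1$ this is $o(t^{-j-1})$. If $j+1$ flights meet $[0,t]$, the first of them ends in $[0,t]$. This proves the assertion about $N_t$.

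The following tuples contribute $o(1)$ to (3.5):

* Tuples with a further long flight between $n_1$ and $n_j$, by (3.6) with $m=j+1$.
* Tuples with some $3\le k_i\le\sqrt t$. The bound (3.6) with $m=j$ then improves by a factor $t^{-1/4}$.
* Tuples with some $k_i=2$ and $\gamma_{n_i+1}<t^{-2/3}$. In the proof of Proposition 3.2, one level $CL^{-1/2}$ is then replaced by $t^{-2/3}$, which gains a factor $t^{-1/6}$.

*Step 2: blocks.* Call a gap *tight* if $k_i\le2$, and *wide* if $k_i>\sqrt t$. The wide gaps cut a tuple into blocks. By Lemma 2.2, the long flights of one block cross the same corridor in the same direction. If $k_i=1$, then $e_{i+1}=\bar e_i$.

Now let $k_i=2$ and $\gamma:=\gamma_{n_i+1}\ge t^{-2/3}$. At collision $n_i+1$, the depth and the incoming angle are $O(1/t)$, and $\gamma=O(t^{-1/2})$. The particle therefore leaves towards the corridor at an angle asymptotic to $2\gamma$. It re-enters the corridor within distance $o(1)$ and crosses it. This intermediate flight has length in $[t^{1/3},t^{3/4}]$, and $e_{i+1}=e_i$.

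Up to negligible tuples, each block is thus a chain whose intermediate flights have lengths in $[t^{1/3},t^{3/4}]$. Its internal pauses tend to zero. Flight lengths differ from the numbers $m_l$ by $O(1)$, so we may impose the length constraints on the $m_l$. The event for a block then depends on boundedly many of the $\xi_l$.

*Step 3: the probability of a block.* Sum (3.2) over all admissible chains. Once the classes of the $p_l$ modulo $\ell$ are fixed, each $m_l$ runs through a coset of $\ell\mathbb Z$. Summing also over the classes of $p_0$ and $p_k$, we get a Riemann sum for
$$\bar\tau c_e\prod_{l=1}^k\frac{dm_l}{m_l^3}\prod_{l=1}^{k-1}\frac{d\rho_{p_l}}{4\ell}(m_l+m_{l+1})\,\mathbf 1_{\{\beta_l<1\}}.$$

For two consecutive flights of lengths $tr$ and $tr'$, we have $\beta_l\to0$. Their common collision gives the factor $tH(e,r;\bar e,r')$ after summation over $p_l$.

Suppose instead that they are joined by an intermediate flight of length $y$, from $p$ to $p'$. The two conditions $\beta<1$ become
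$$y^2>y_*^2:=\frac{td}8\max\Big\{\frac{\rho_p\,r}{a_p},\ \frac{\rho_{p'}r'}{b_{p'}}\Big\}.$$
The intermediate flight and its two collisions then give asymptotically
$$\Big(\frac d{4\ell}\Big)^2\rho_p\rho_{p'}\,t^2rr'\int_{y_*}^\infty\frac{dy}{y^3}=\frac{td}{4\ell^2}\min\{b_{p'}\rho_p\,r,\ a_p\rho_{p'}r'\}.$$
The sum over $p$ and $p'$ is $tH(e,r;e,r')$.

To justify the limit, scale the long flights by $t$ and the intermediate ones by $\sqrt t$. The bound (3.2) is uniform, chains with $y<y_*/2$ are empty, and the sets $\{y=y_*\}$ are Lebesgue null. Each link is bounded by $Ct(r+r')$. The only unbounded durations, $r_1$ and $r_j$, occur in at most one link each. So dominated convergence applies. A block of $s$ long flights with first type $e$ has probability
$$t^{-s-1}\Big(\bar\tau c_e\int\prod H\,\prod\frac{dr_i}{r_i^3}+o(1)\Big), \tag{3.7}$$
where the products run over its links and its long flights.

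*Step 4: wide gaps.* By Step 1, we may assume that the wide gaps contain no long flight. Apply Lemma 3.4 with $h=1$. Outside an event of measure $O(t^{-\infty})$, every wide gap satisfies $|g_i-\bar\tau k_i/t|\le3\varepsilon$. The constraint $g_i\le G_i$ can therefore be replaced, for upper and lower bounds, by $k_i\le(G_i\pm3\varepsilon)t/\bar\tau$.

For fixed indices, Lemma 2.1 makes the blocks independent up to an error $O(t^{-\infty})$. If there are $b$ blocks, we multiply $b$ factors (3.7) and $b-1$ factors $G_it/\bar\tau$, and let $\varepsilon\to0$. All powers of $t$ and $\bar\tau$ cancel against the prefactor in (3.5). Summing over the choices of tight and wide gaps gives the expansion of the product in (3.4). ∎

We now pass from flights to paths. For a type $e$ and $0\le\sigma\le1$, let $f_e(\sigma)$ be the average of $f(\cdot,v_e)$ over one period of the line in the corridor at distance $\sigma d$ from the edge of departure. Define $\Gamma:\mathbb E_j\to\mathcal C$ by
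$$\Gamma(s)=\sum_{i=1}^j\int_{[0,s]\cap I_i}f_{e_i}\Big(\frac{x-u_i}{r_i}\Big)\,dx.$$
If $r_1=\infty$, the first integrand is $f_{e_1}(1)$. If $r_j=\infty$, the last is $f_{e_j}(0)$. With these conventions $\Gamma$ is continuous. Let $D_0=\{0\}$, and let $D_j$ be the closure of $\Gamma(\mathbb E_j)$. These sets increase with $j$, because a flight may miss $[0,1]$.

**Theorem 3.6.** *Let $f$ be continuous with mean zero. For every $j\ge1$,*
$$t^j\,\mathbf P(Y_t\in\cdot)\to\mathbf C_j:=\nu_j\circ\Gamma^{-1}\qquad\text{in }\mathbb M(\mathcal C\setminus D_{j-1}).$$
*In particular, (1.3) holds, with a finite limit, for every Borel set $A$ that is bounded away from $D_{j-1}$ and has $\mathbf C_j(\partial A)=0$.*

*Proof.* Let $\psi$ be bounded and uniformly continuous, and suppose that it vanishes within distance $2\delta$ of $D_{j-1}$. Deleting one flight from a configuration shows that
$$\operatorname{dist}(\Gamma,D_{j-1})\le\|f\|_\infty\min_i|I_i\cap[0,1]|. \tag{3.8}$$
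We use this to pull test sets back to configurations, as Das, Fasen-Hartmann and Klüppelberg (2019) do with an order-statistic bound for linear maps. Put $K_\delta=\{\operatorname{dist}(\Gamma,D_{j-1})\ge\delta\}$. We claim that
$$\int\psi\circ\Gamma\,d\nu_{j,t}\to\int\psi\circ\Gamma\,d\nu_j,\qquad\limsup_{t\to\infty}\nu_{j,t}(K_\delta)<\infty. \tag{3.9}$$

Let $j\ge2$. On $K_\delta$, (3.8) bounds all durations from below. It also confines $w$, the pauses and $r_2,\dots,r_{j-1}$ to $[0,1]$. So $K_\delta$ is compact, and Proposition 3.5 gives (3.9).

For $j=1$, integrate first in $w$. This gives a continuous function of $r_1$ that vanishes near zero and is $O(1+r_1)$. By (3.3), $\nu'_{1,t}(r_1>r)\le Cr^{-2}$, which provides uniform integrability. So (3.9) holds in this case too.

Let $\Gamma_t$ be the path built from the long flights that meet $[0,t]$. We next show that, for every $\varepsilon>0$,
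$$\mathbf P\big(N_t\le j,\ \|Y_t-\Gamma_t\|_\infty>\varepsilon\big)=O(t^{-\infty}). \tag{3.10}$$
Under $\mathbf P$, the last collision before time zero has density $\tau/\bar\tau\in L^{3/2}(\mu)$. By Hölder's inequality, Lemma 3.4 therefore holds under $\mathbf P$ as well. We have $\mu(\hat f)=0$, only $O(t)$ flights meet $[0,t]$, and an incomplete short flight contributes $O(L)$. So the short flights contribute at most $\varepsilon t/2$ to the integral in (1.1), uniformly in $s$, outside an event of probability $O(t^{-\infty})$.

Consider now a long flight of type $e$ and duration $\tau$. At time $x$ after its start, the velocity is $v_e+o(1)$, and the distance from the edge of departure is $(x/\tau)d+o(1)$. Average over successive periods and use the uniform continuity of $f$. Over any subinterval $I$ of the flight, the integral of $f$ differs from $\int_If_e(x/\tau)\,dx$ by $o(|I|)+O(1)$. This proves (3.10).

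Take $\varepsilon<\delta$. The event $\{N_t>j\}$ has probability $o(t^{-j})$. On $\{N_t<j\}$ we have $\Gamma_t\in D_{j-1}$, so $\psi(Y_t)=0$ outside the event in (3.10). On $\{N_t=j\}$, outside that event, $\psi(Y_t)$ and $\psi(\Gamma_t)$ both vanish unless the configuration lies in $K_\delta$. They differ by at most $m_\psi(\varepsilon)$, where $m_\psi$ is the modulus of continuity of $\psi$.

Finally, the expected number of $j$-tuples that meet $[0,t]$ on the event $\{N_t>j\}$ is at most $(j+1)\mathbf E\binom{N_t}{j+1}=o(t^{-j})$. Hence
$$\Big|t^j\,\mathbf E\psi(Y_t)-\int\psi\circ\Gamma\,d\nu_{j,t}\Big|\le m_\psi(\varepsilon)\,\nu_{j,t}(K_\delta)+o(1).$$
Let $t\to\infty$ and then $\varepsilon\to0$, using (3.9). ∎

For a set $A\subset\mathcal C$, define $\mathcal J(A)=\inf\{j\ge0:A\cap D_j\ne\emptyset\}$.

**Corollary 3.7.** *If $A$ is closed, then $\mathbf P(Y_t\in A)=O(t^{-\mathcal J(A)})$. If $A$ is open and $\mathcal J(A)<\infty$, then $\liminf t^{\mathcal J(A)}\mathbf P(Y_t\in A)>0$. In particular, $Y_t$ satisfies a full large deviation principle with speed $\log t$ and good rate function $y\mapsto\mathcal J(\{y\})$.*

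*Proof.* The paths $Y_t$ and the sets $D_j$ lie in the compact set of $\|f\|_\infty$-Lipschitz paths that start at zero. Within that set, a closed set disjoint from $D_{j-1}$ is bounded away from it. This gives the upper bound.

If $A$ is open and $\mathcal J(A)=j\ge1$, then $A$ contains a ball that is centred in $\Gamma(\mathbb E_j)$ and bounded away from $D_{j-1}$. This ball has positive $\mathbf C_j$-measure, since $\nu_j$ has full support. If $\mathcal J(A)=0$, apply the upper bound to the complement of $A$. ∎

## 4. Applications

### 4.1. The position of the particle

Let $f$ be the velocity, so that $f_e\equiv v_e$. Let $V$ be the finite set of corridor directions, and put
$$c_v=\sum_{e:\,v_e=v}c_e=\frac{\ell}{\pi|Q|}\sum d^2,$$
where the last sum runs over the corridors parallel to $v$, modulo $\mathbb Z^2$. The set $D_j$ consists of the paths that move with a constant velocity from $V$ on each of at most $j$ intervals, and rest otherwise.

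Two flights in contact have the same direction, so together they produce the path of a single flight. Thus $\Gamma$ maps every contact term of (3.4) into $D_{j-1}$. Outside $D_{j-1}$, the measure $\mathbf C_j$ is the image of
$$dw\,\prod_{i<j}dg_i\,\prod_{i\le j}c_{v_i}r_i^{-3}\,dr_i. \tag{4.1}$$
For the position, therefore, the long flights may be treated as independent at every order $j$.

**Proposition 4.1.** *Let $S=\bigcup_{v\in V}[0,1]v$, and let $\Pi$ be the convex hull of $V$.*

(a) *In $\mathbb M(\mathbb R^2\setminus\{0\})$, $t\,\mathbf P(X_t/t\in\cdot)$ converges to a measure on $S$. For each $v\in V$, it has density $c_va^{-3}\,da$ at $av$, $0<a<1$, and an atom of mass $c_v/2$ at $v$.*

(b) *In $\mathbb M(\mathbb R^2\setminus S)$, $t^2\,\mathbf P(X_t/t\in\cdot)$ converges to the measure with density*
$$\sum_{\{v,v'\}}\frac{c_vc_{v'}}{|\det(v,v')|}\,\frac{2(1-a-b)+ab}{2a^3b^3}\,\mathbf 1_{\{a,b>0,\ a+b<1\}},\qquad x=av+bv'.$$
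*The sum runs over unordered pairs of linearly independent vectors in $V$.*

(c) *If $B$ is closed and disjoint from $\Pi$, then $\mathbf P(X_t/t\in B)=O(t^{-\infty})$.*

*Proof.* The Lipschitz map $y\mapsto y(1)$ sends $D_1$ onto $S$, and every $D_j$ into $\Pi$. Part (c) follows from Corollary 3.7. For the other parts, we compute the image of (4.1).

A flight contained in $[0,1]$ has duration $a$ with density $a^{-3}$. A flight cut by one given end of $[0,1]$ has overlap $a$ with density $\int_a^\infty r^{-3}dr=a^{-2}/2$.

For one flight, the total is $(1-a)a^{-3}+a^{-2}=a^{-3}$. Flights that cover $[0,1]$ have mass $\int_1^\infty(r-1)r^{-3}dr=1/2$. This proves (a).

For two flights in a given order, with overlaps $a$ and $b$, put $z=1-a-b$. According as neither, one or both flights are cut, the contributions add up to
$$\frac1{a^3b^3}\Big(\frac{z^2}2+\frac{(a+b)z}2+\frac{ab}4\Big)=\frac{2z+ab}{4a^3b^3}.$$
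Parallel pairs end in $S$. Add the two orders and change variables to obtain (b). ∎

Formula (1.2) is the case $V=\{(\pm1,0),(0,\pm1)\}$. The endpoint exhibits only the exponents 1 and 2, but events that involve the whole path exhibit all of them.

**Example 4.2.** Take the discs of Section 1. Let $h>0$ and $0<z<1$, where $z/h$ is not an odd integer. Consider motion along a diagonal channel:
$$A=\{y:\ |y_1(s)-y_2(s)|<h\text{ for all }s,\quad y_1(1)+y_2(1)>z\}.$$
Within the channel, the first flight has length less than $h$, and each later flight has length less than $2h$. Flights that alternate between the directions $(1,0)$ and $(0,1)$ come arbitrarily close to these bounds. Thus
$$\mathcal J(A)=\mathcal J(\bar A)=\min\{j:(2j-1)h>z\},$$
and $\mathbf P(Y_t\in A)$ has exact order $t^{-\mathcal J(A)}$. ∎

### 4.2. Other observables

**Example 4.3.** Let $f$ be real-valued, and let $f^*=\max\{0,\max_{e,\sigma}f_e(\sigma)\}$. Every path in every $D_j$ has $y(1)\le f^*$. If $f^*>0$, a single very long flight comes arbitrarily close to this value. So for all but countably many $z\in(0,f^*)$,
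$$t\,\mathbf P\Big(\frac1t\int_0^tf\circ\Phi^s\,ds>z\Big)\to\mathbf C_1\{y:y(1)>z\}\in(0,\infty).$$
For $z>f^*$ the probability is $O(t^{-\infty})$. ∎

The last example shows that the contact terms cannot be dropped in general.

**Example 4.4.** Take the same discs, so that $d=1-2\rho$ and $\ell=1$. Let $e$ be the upward crossing in direction $(1,0)$. Choose $f$ with $f_e(\sigma)=\sigma$, $f_{\bar e}(\sigma)=1-\sigma$, and all other profiles zero. Its mean can be set to zero by changing $f$ near a direction outside $V$. During a rightward crossing, the derivative of a limit path records the height of the particle in the corridor.

Consider an upward crossing followed by a second rightward crossing, both complete, with durations $r$ and $r'$. Put $z=1-r-r'>0$. These paths lie outside $D_1$, and their $\mathbf C_2$-mass is
$$\Big(\frac{c^2z^2}8+\frac{cz}2\,H\Big)\frac{dr\,dr'}{(rr')^3},\qquad H=\frac{\rho d}4\times\begin{cases}r+r',&\text{second crossing downward},\\\min(r,r'),&\text{second crossing upward}.\end{cases}$$
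The second term is carried by paths with no pause between the crossings, to which independent flights would give no mass. As the corridors narrow, it is of order $d^3$, while the first term is of order $d^4$. ∎

## 5. Conclusion

The polynomial large deviations of the planar infinite-horizon billiard flow are governed by the measures (3.4). Successive macroscopic flights are either asymptotically independent, or joined by one grazing collision, or joined by one crossing of length of order $\sqrt t$. No other mechanism contributes to the limits.

Our theorem concerns the equilibrium measure in two dimensions. It does not identify the decay rate of events that no finite number of flights can produce, such as positions outside $t\Pi$. That rate, other initial laws, and higher-dimensional tables are natural next questions.

## References

Baeriswyl, F. and Wintenberger, O. (2025). Sample-path large deviations for functionals of Poisson cluster processes. arXiv:2504.17363.

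Bálint, P., Butterley, O. and Melbourne, I. (2019). Polynomial decay of correlations for flows, including Lorentz gas examples. *Comm. Math. Phys.* **368**.

Bálint, P. and Terhesiu, D. (2024). Generalized law of the iterated logarithm for the Lorentz gas with infinite horizon. arXiv:2403.19582.

Bleher, P. M. (1992). Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon. *J. Stat. Phys.* **66**.

Chen, B., Rhee, C.-H. and Zwart, B. (2020). Sample-path large deviations for a class of heavy-tailed Markov additive processes. arXiv:2010.10751.

Chernov, N. and Dolgopyat, D. (2009). Anomalous current in periodic Lorentz gases with infinite horizon. *Russian Math. Surveys* **64**.

Chernov, N. and Markarian, R. (2006). *Chaotic Billiards.* American Mathematical Society.

Das, B., Fasen-Hartmann, V. and Klüppelberg, C. (2019). Tail probabilities of random linear functions of regularly varying random vectors. arXiv:1904.06824.

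Demers, M. F. and Zhang, H.-K. (2011). Spectral analysis of the transfer operator for the Lorentz gas. *J. Mod. Dyn.* **5**.

Fouxon, I. and Ditlevsen, P. (2019). Refined central limit theorem and infinite density tail of the Lorentz gas from Lévy walk. arXiv:1908.03094.

Freitas, A. C. M., Freitas, J. M., Muhammad, M. and Todd, M. (2026). Large deviations for heavy tailed observations along chaotic orbits. arXiv:2612.08460.

Lindskog, F., Resnick, S. I. and Roy, J. (2014). Regularly varying measures on metric spaces: hidden regular variation and hidden jumps. *Probab. Surv.* **11**.

Melbourne, I. and Nicol, M. (2008). Large deviations for nonuniformly hyperbolic systems. *Trans. Amer. Math. Soc.* **360**.

Melbourne, I., Pène, F. and Terhesiu, D. (2021). Local large deviations for periodic infinite horizon Lorentz gases. arXiv:2108.13748.

Merlevède, F., Peligrad, M. and Rio, E. (2009). Bernstein inequality and moderate deviations under strong mixing conditions. In *High Dimensional Probability V*, IMS Collections **5**.

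Nándori, P., Szász, D. and Varjú, T. (2014). Tail asymptotics of free path lengths for the periodic Lorentz process: on Dettmann's geometric conjectures. *Comm. Math. Phys.* **331**.

Rey-Bellet, L. and Young, L.-S. (2008). Large deviations in non-uniformly hyperbolic dynamical systems. *Ergodic Theory Dynam. Systems* **28**.

Rhee, C.-H., Blanchet, J. and Zwart, B. (2019). Sample path large deviations for Lévy processes and random walks with regularly varying increments. *Ann. Probab.* **47**.

Szász, D. and Varjú, T. (2007). Limit laws and recurrence for the planar Lorentz process with infinite horizon. *J. Stat. Phys.* **129**.

Zarfaty, L., Peletskyi, A., Fouxon, I., Denisov, S. and Barkai, E. (2018). Dispersion of particles in an infinite-horizon Lorentz gas. *Phys. Rev. E* **98**; arXiv:1712.04397.
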